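# Smooth families of minimal models over simply connected compact bases are products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth Kähler family of manifolds with nef canonical bundle over a simply connected compact Kähler base is a product. More generally, the Weil–Petersson class of such a family comes from the fundamental group of the base. In particular, every complete curve in the moduli stack of canonically polarized manifolds has infinite image in the fundamental group of the stack. No Torelli theorem and no abundance hypothesis is used. The main step is an identity in the quantum cohomology of the family pulled back to an arbitrary smooth 2-sphere.

## 1. Introduction

### Known results

Moduli spaces of higher-dimensional varieties are expected to share the hyperbolicity properties of the moduli space of curves. Two forms of this are known.

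* **Algebraic hyperbolicity.** Bases of families of maximal variation are of log general type. This is due to Viehweg–Zuo and Campana–Păun [VZ, CP] for canonically polarized fibres, Popa–Schnell [PS] for fibres with good minimal models, Wei–Wu [WW] for pairs, and Casalaina-Martin–Zhjeqi [CMZ] over Deligne–Mumford stacks.
* **Analytic hyperbolicity.** Brody and Kobayashi hyperbolicity results were proved by Viehweg–Zuo, To–Yeung and Deng [VZ, TY, De].

The third form is topological. Teichmüller space contains no compact subvariety of positive dimension, so a family of curves can vary over a compact base only if the base has infinite fundamental group. The first two forms do not imply this: a general surface of high degree in $\mathbb P^3$ is of general type, Kobayashi hyperbolic and simply connected.

Lü, Sun and Zuo [LSZ] posed the problem of topological hyperbolicity for moduli of polarized manifolds with semiample canonical bundle. They proved that subvarieties have infinite, nonabelian fundamental group in two cases: when the period map is quasi-finite, and for elliptic surfaces of Kodaira dimension one without multiple fibres. Their arguments use variations of Hodge structure. These do not detect all moduli, since the Torelli theorem already fails for surfaces of general type. For arbitrary canonically polarized fibres, isotriviality was known over bases that are special in Campana's sense [Ta].

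### New results

A **minimal family** is a proper holomorphic submersion $f:X\to B$ of connected complex manifolds, with connected fibres of dimension $n\ge1$, such that:

* $X$ carries a closed real $(1,1)$-form $\omega$ that is Kähler on every fibre;
* every $c_1(K_{X_b})$ is nef, that is, lies in the closure of the Kähler cone.

Every smooth projective family with nef canonical bundles is a minimal family.

**Theorem A.** *If $f:X\to B$ is a minimal family over a simply connected compact Kähler manifold, then $X\cong F\times B$ over $B$, where $F$ is a fibre.*

This is a special case of the following.

**Theorem B.** *Let $f:X\to B$ be a minimal family, with $B$ not necessarily compact. Let $g:Z\to B$ be a holomorphic map from a connected compact Kähler manifold. Put $\Gamma=g_*\pi_1(Z)\subset\pi_1(B)$, and let $d$ be the maximal rank of the Kodaira–Spencer map of $X\times_BZ\to Z$.*

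1. *There is a class in $H^2(\Gamma,\mathbb R)$ whose $d$-th power has nonzero pullback to $Z$. In particular $H^{2d}(\Gamma,\mathbb R)\neq0$.*
2. *If $H^2(\Gamma,\mathbb R)=0$, for instance if $\Gamma$ is finite, then the family becomes a product over the universal cover of $Z$.*

**Corollary.** *Suppose in addition that $B$ is Kähler. If the fibres over an irreducible compact subvariety $W\subset B$ are not all isomorphic, then $\pi_1(W^{\rm norm})\to\pi_1(B)$ has infinite image. If this holds for all such $W$ of positive dimension, then the universal cover of $B$ has no compact subvariety of positive dimension.*

For example, let $B$ be the smooth projective base of a canonically polarized family of maximal variation. It is of general type by [CP], and the Corollary shows that its fundamental group is generically large. Kollár's nonvanishing theorem for such varieties [Ko, Ch. 16] then gives $H^0(B,mK_B)\ne0$ for all $m\ge2$.

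**Theorem C.** *Let $X\to C$ be a non-isotrivial smooth family of canonically polarized manifolds over a smooth projective curve. Give a fibre $F$ a Kähler form in the class $c_1(K_F)$. Then the monodromy $\pi_1(C)\to\pi_0\operatorname{Symp}(F)$ has infinite image. Consequently $\pi_1(C)$ has infinite image in the topological fundamental group of the (possibly singular) moduli stack.*

Section 5 extends Theorem B(1) to relatively snc KSBA stable pairs with standard coefficients. Only that section uses the orbifold Seidel representation from the preprint [TW].

Both conditions in the definition of a minimal family are needed. Blowing up the diagonal of $S\times S$, for a smooth quintic surface $S$, gives a nontrivial family over $S$ with non-minimal fibres. The twistor family of a K3 surface is a nontrivial family over $\mathbb P^1$ with no form $\omega$.

These results settle the infiniteness part of the Lü–Sun–Zuo problem for compact subvarieties. They do not treat noncompact subvarieties, and they do not show that the groups are nonabelian or of exponential growth.

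### Method

We pull the family back along a smooth, usually non-holomorphic, map $S^2\to B$. This gives a Hamiltonian fibration. By Seidel, Lalonde–McDuff–Polterovich and McDuff [Se, LMP, M1], its pseudoholomorphic sections define a unit in the quantum cohomology of the fibre. From this we deduce that the Weil–Petersson class vanishes on the sphere.

McDuff proved that the cohomology ring of such a fibration splits when its vertical Gromov–Witten invariants vanish [M1, Thm. 1.2]. She obtained related results for negatively monotone fibres under extra hypotheses, such as generation of the even cohomology by divisors [M2, Thm. 1.2]. Theorem 2.1 needs no hypothesis of this kind, because it works with vertical quantum powers of a divisor class rather than with cup products.

## 2. Fibrations over the sphere

Let $\pi:P\to S^2$ be a smooth fibre bundle with closed connected fibre $F$ of real dimension $2n$. Let $\omega$ be a closed 2-form on $P$ that is nondegenerate on the fibres. Let $J^v$ be a smooth family of compatible almost complex structures on the fibres. Put $K=-c_1(T^{\rm vert}P)$, and let $h\in H^2(P)$ be the pullback of the positive generator of $H^2(S^2,\mathbb Z)$. We assume:

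**(N)** $K\cdot\beta\ge0$ for the class $\beta$ of every $J^v$-holomorphic sphere in a fibre.

**Theorem 2.1.** *There is a class $\sigma\in H_2(P,\mathbb Z)$ with $h\cdot\sigma=1$ and $K\cdot\sigma=0$ such that*
$$\int_Pu^{n+1}=(n+1)\,(u\cdot\sigma)\int_Fu^n\qquad\text{for all }u\in H^2(P,\mathbb R).\tag{1}$$
*In particular $\int_PK^{n+1}=0$.*

### Facts from Gromov–Witten theory

We use only even cohomology. The **degree** $|a|$ of a class means half its cohomological degree.

Let $(M,\Omega)$ be a closed symplectic manifold of dimension $2N$. Its Novikov ring $\Lambda$ consists of the real formal sums $\sum_{\beta\in H_2(M,\mathbb Z)} r_\beta q^\beta$ with finitely many nonzero terms below each bound on $\Omega\cdot\beta$. The genus zero invariants have the following standard properties [FO, M1]; see also [Hi].

**(G1)** $\langle a,b,e\rangle_\beta=0$ unless $|a|+|b|+|e|=N+c_1(M)\cdot\beta$. For any given compatible $J$, it also vanishes unless $\beta$ is represented by a $J$-holomorphic genus zero stable map.

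**(G2)** $\langle a,b,e\rangle_0=\int_M abe$. For $\beta\ne0$ and $u\in H^2(M)$, one has $\langle u,a,b\rangle_\beta=(u\cdot\beta)\langle a,b\rangle_\beta$.

**(G3)** The product defined by $\int_M(a*b)\,e=\sum_\beta\langle a,b,e\rangle_\beta\, q^\beta$ is commutative and associative, with unit $1$.

Let $\alpha$ be an area form on $S^2$. For $r\gg0$ the form $\Omega=\omega+r\pi^*\alpha$ is symplectic, so $P$ is a Hamiltonian fibration. Let $\iota:F\to P$ be the inclusion of a fibre. For each class $\sigma$ with $h\cdot\sigma=1$, define $s_\sigma\in H^{ev}(F)$ by
$$\int_Fs_\sigma\, b=\langle h,h,\iota_!b\rangle_\sigma .$$

**(G4)** [Se; M1, §§1.2–1.3] The Seidel element, which is the sum of the $s_\sigma$ weighted by Novikov monomials, is invertible in the quantum cohomology of $F$. This holds for every closed symplectic fibre.

### Proof of Theorem 2.1

**Step 1: sections through a point.** This step follows [M2, Lemma 2.1]. By (G1) and (N), the quantum product of $a$ and $b$ in $F$ has only components of degree at least $|a|+|b|$. So the classes of positive degree span a proper ideal in the quantum cohomology of $F$. By (G4), the Seidel element is not in this ideal. Therefore
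$$c:=\sum_{h\cdot\sigma=1}\langle h,h,\mathrm{pt}\rangle_\sigma\,q^\sigma\ \ne\ 0 .$$
Since $c_1(P)=2h-K$, (G1) shows that $K\cdot\sigma=0$ for every $\sigma$ occurring in $c$.

**Step 2: vertical and horizontal operators.** Split $TP$ into the vertical bundle and its $\omega$-orthogonal complement. Let $J$ equal $J^v$ on the first summand and the lift of the complex structure of $S^2$ on the second. Then $J$ is $\Omega$-compatible and $\pi$ is holomorphic. Hence the class $\beta$ of a stable map has $h\cdot\beta\ge0$. If $h\cdot\beta=0$, the map lies in a fibre, and $c_1(P)\cdot\beta\le0$ by (N).

For $a\in H^{ev}(P,\mathbb R)$, decompose quantum multiplication by $a$ on $H^{ev}(P)\otimes\Lambda$ as
$$a*{}=M_0(a)+M_1(a)+M_2(a)+\cdots,$$
where $M_j(a)$ collects the terms with $h\cdot\beta=j$. By (G1), $M_0(a)$ raises degrees by at least $|a|$. By (G3), $M_0(a)1=a$ and $M_0(a)b=M_0(b)a$.

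Put
$$\mathsf H=M_0(h),\qquad \mathsf S=M_1(h).$$
By (G2), $\mathsf H$ is cup product with $h$, so $\mathsf H^2=0$. The degree zero component of $\mathsf S(h)$ is $c\cdot1$.

The operators $a*$ and $h*$ commute. Taking the parts of their commutator with $h\cdot\beta=0$ and $h\cdot\beta=1$ gives
$$[M_0(a),\mathsf H]=0,\qquad [M_0(a),\mathsf S]=[\mathsf H,M_1(a)].\tag{2}$$

**Step 3: the operator $\mathsf{HSH}$.** Multiply the second identity in (2) by $\mathsf H$ on both sides. Since $\mathsf H^2=0$, we find that $\mathsf{HSH}$ commutes with every $M_0(a)$. Thus
$$\mathsf{HSH}(a)=\mathsf{HSH}\,M_0(a)1=M_0(a)\big(h\cup\mathsf S(h)\big).$$
The class $h\cup \mathsf S(h)$ equals $ch$ plus terms of degree greater than $1$. Therefore
$$\mathsf{HSH}=c\,\mathsf H+\mathsf R,\tag{3}$$
where $\mathsf R$ raises degrees by more than $1$.

Fix $u\in H^2(P,\mathbb R)$, and let $\partial$ be the derivation of $\Lambda$ with $\partial q^\beta=(u\cdot\beta)q^\beta$. Apply $\partial$ to operators entry by entry, in a homogeneous basis of $H^{ev}(P,\mathbb R)$. Then $\partial\mathsf H=0$, and (G2) gives $\mathsf S':=\partial\mathsf S=M_1(u)$. Differentiating (3) yields
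$$\mathsf H\mathsf S'\mathsf H=(\partial c)\,\mathsf H+\partial\mathsf R,\tag{4}$$
and $\partial\mathsf R$ still raises degrees by more than $1$.

**Step 4: a telescoping sum.** Put $\mathsf U=M_0(u)$, which raises degrees by at least $1$. By (2), $[\mathsf U,\mathsf S]=[\mathsf H,\mathsf S']$. Hence
$$\mathsf U^{n+1}\mathsf S-\mathsf S\mathsf U^{n+1}=\sum_{i=0}^n\mathsf U^i(\mathsf H\mathsf S'-\mathsf S'\mathsf H)\mathsf U^{n-i}.$$
Apply both sides to $h=\mathsf H1$. There are no classes of degree greater than $n+1$, so $\mathsf U^{n+1}h=0$. Also $\mathsf H$ commutes with $\mathsf U$, and $\mathsf Hh=0$. We obtain
$$\mathsf U^{n+1}\mathsf S(h)=\sum_{i=0}^n\mathsf U^i(\mathsf H\mathsf S'\mathsf H)\mathsf U^{n-i}1 .$$
By degree, only the component $c\cdot1$ of $\mathsf S(h)$ contributes on the left. Likewise the term $\partial\mathsf R$ in (4) contributes nothing on the right. Thus
$$c\;\mathsf U^{n+1}1=(n+1)(\partial c)\;\mathsf H\mathsf U^n1.\tag{5}$$

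We have $\mathsf U^k1=u^k$ plus terms in $q^\beta$ with $\Omega\cdot\beta>0$. Choose a class $\sigma$ of least $\Omega$-area among those with nonzero coefficient $c_\sigma$ in $c$. This choice does not depend on $u$. The coefficient of $q^\sigma$ in (5) is
$$c_\sigma\,u^{n+1}=(n+1)(u\cdot\sigma)\,c_\sigma\,h\,u^n .$$
Dividing by $c_\sigma$ and integrating proves (1). ∎

## 3. A Weil–Petersson form for minimal families

For a minimal family $f:X\to B$ and $\varepsilon>0$, put
$$K=c_1(K_{X/B}),\qquad\xi=K+\varepsilon[\omega],\qquad\mu=\frac{n\int_FK\xi^{n-1}}{\int_F\xi^n},$$
and
$$\lambda_\varepsilon=f_*\Big(K\xi^n-\frac{\mu}{n+1}\,\xi^{n+1}\Big)\in H^2(B,\mathbb R).$$
The class $\xi$ is Kähler on every fibre, and $\lambda_\varepsilon$ is compatible with base change. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$.

A compact Kähler manifold with a nonzero holomorphic vector field that vanishes somewhere is uniruled [Fu]. A manifold with nef canonical bundle is not uniruled. Hence:

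**(V)** On a fibre of a minimal family, a holomorphic vector field with a zero vanishes identically.

For a single manifold, the next lemma is due to Jian–Shi–Song in the semiample case and to Sjöström Dyrefelt and Song in general [JSS, SD, So]. We follow their method to obtain uniformity in a family. We write cscK for "constant scalar curvature Kähler".

**Lemma 3.1.** *Let $f:X\to Z$ be a minimal family with $Z$ compact. For all sufficiently small $\varepsilon>0$, the class $\xi$ contains a smooth closed real $(1,1)$-form $\Theta$ whose restriction to every fibre is cscK.*

*Proof.* Let $F$ be a fibre and $\theta$ a Kähler form in $\xi|_F$. Write $\theta_\varphi=\theta+dd^c\varphi$ and $V=\int_F\theta^n$. For a closed real $(1,1)$-form $\chi$, define a functional on Kähler potentials by $\mathcal J_\chi(0)=0$ and
$$\frac{d}{dt}\mathcal J_\chi(\varphi)=\frac1V\int_F\dot\varphi\,\big(n\chi\wedge\theta_\varphi^{n-1}-c_\chi\theta_\varphi^n\big),\qquad c_\chi=\frac nV\int_F\chi\wedge\theta^{n-1}.$$
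It is linear in $\chi$, and bounded if $\chi$ is $dd^c$-exact. Let $I(\varphi)=V^{-1}\int\varphi(\theta^n-\theta_\varphi^n)$. Then $\mathcal J_\theta$ is Aubin's functional $I-J$, so $0\le\mathcal J_\theta\le I$. The Mabuchi functional is
$$\mathcal M=\operatorname{Ent}+\mathcal J_{dd^c\log\det\theta},\qquad \operatorname{Ent}(\varphi)=\frac1V\int_F\log\frac{\theta_\varphi^n}{\theta^n}\;\theta_\varphi^n .$$
We use three known results.

* **(a)** [Ti] There is $a>0$ such that $\int_F e^{-a(\varphi-\sup\varphi)}\theta^n$ is bounded over all Kähler potentials. By Jensen's inequality, $\operatorname{Ent}\ge aI-C$.
* **(b)** [Ch, Thm. 1.1] Let $\chi$ be Kähler. Suppose there is $\tau>0$ such that every irreducible subvariety $W\subset F$ of dimension $p\geq1$ satisfies
$$\int_W(c_\chi\theta^p-p\chi\wedge\theta^{p-1})\ge(n-p)\,\tau\int_W\theta^p .$$
Then $\mathcal J_\chi$ is bounded below.
* **(c)** [CC] If $\mathcal M\ge\delta I-C$ for some $\delta>0$, then $[\theta]$ contains a cscK metric.

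The exponent $a$ can be chosen independently of the fibre and of $\varepsilon\in(0,1]$. To see this, fix a smooth $(1,1)$-form $\rho_0$ representing $K$, and choose $k$ with $\rho_0+\omega\le k\omega$ on all fibres. After adding a fixed smooth function, every $\theta$-potential is $k\omega|_F$-plurisubharmonic. Tian's exponent for $k\omega|_F$ depends only on a finite cover by coordinate balls, bounds for local potentials, and a lower bound for the Green function. These are uniform in a smooth compact family. The constants $C$ need not be uniform.

Let $\kappa=K|_F$ and $\gamma=[\omega]|_F$. Let $\nu$ be the largest $j$ with $\int_F\kappa^j\gamma^{n-j}\neq0$. For $j>\nu$, the classes $(\kappa+t\gamma)^j$ are represented by positive forms whose mass tends to zero as $t\to 0$, so $\kappa^j=0$. Intersection numbers of nef classes on subvarieties are nonnegative. Hence, for $\dim W=p$,
$$p\int_W\kappa\,\xi^{p-1}=\sum_{j\le\min(\nu,p)}j\binom pj\varepsilon^{p-j}\int_W\kappa^j\gamma^{p-j}\ \le\ \nu\int_W\xi^p.\tag{6}$$
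For $W=F$, the same expansion shows that $\mu\to\nu$ as $\varepsilon\to0$. Both $\mu$ and $\nu$ are independent of the fibre.

Put $\delta=a/2$, and take $\varepsilon$ so small that $\nu-\mu\le\delta/2$. Let $\chi$ be a Kähler form in $\kappa+\delta\xi|_F$, so that $c_\chi=\mu+n\delta$. For $p<n$, (6) gives
$$\int_W(c_\chi\theta^p-p\chi\wedge\theta^{p-1})\ge\big(\mu-\nu+(n-p)\delta\big)\int_W\theta^p\ge(n-p)\frac\delta2\int_W\theta^p .$$
For $p=n$, both sides of the inequality in (b) vanish. So $\mathcal J_\chi$ is bounded below, and
$$\mathcal M\ge aI+\mathcal J_\chi-\delta\mathcal J_\theta-C\ge\delta I-C'.$$
By (c), every fibre has a cscK metric in $\xi$.

This metric is unique up to $\operatorname{Aut}_0(F)$ by [BB]. By Lichnerowicz's theorem, a holomorphic vector field on a cscK manifold is the sum of a parallel field and a holomorphic field with a zero. So (V) shows that $\operatorname{Aut}_0(F)$ acts isometrically, and the metric is unique.

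The linearization of the cscK equation is the Lichnerowicz operator, whose kernel consists of the constants by (V). Normalize the potentials relative to $\rho_0+\varepsilon\omega$ by $\int_F\varphi\,\omega^n=0$. The implicit function theorem and uniqueness show that they form a smooth function $\varphi$ on $X$. Take $\Theta=\rho_0+\varepsilon\omega+dd^c\varphi$. ∎

Formula (7) below is due to Fujiki and Schumacher [FS]. We include the short computation.

**Proposition 3.2.** *In the situation of Lemma 3.1, $\lambda_\varepsilon$ is represented by a smooth semipositive $(1,1)$-form $\eta$ on $Z$. At each point, the rank of $\eta$ is at least the rank of the Kodaira–Spencer map. If $\eta=0$, the family becomes a product over the universal cover of $Z$.*

*Proof.* Locally write $\Theta=dd^c\phi$, with fibre coordinates $z^\alpha$. The global form $\rho=dd^c\log\det(\phi_{\alpha\bar\beta})$ represents $K$. Define $\eta$ by integration along the fibres:
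$$\eta=f_*\Big(\rho\wedge\Theta^n-\frac\mu{n+1}\Theta^{n+1}\Big).$$

To evaluate $\eta$, restrict to a holomorphic disc with coordinate $t$. Put
$$v=\partial_t-\phi^{\bar\beta\alpha}\phi_{t\bar\beta}\,\partial_\alpha,\qquad \psi=\phi_{t\bar t}-\phi^{\bar\beta\alpha}\phi_{t\bar\beta}\phi_{\alpha\bar t},\qquad A=\bar\partial v|_{X_t}.$$
Here $v$ is the lift of $\partial_t$ that is $\Theta$-orthogonal to the fibres, and $A$ represents the Kodaira–Spencer class of $\partial_t$.

At a given point, choose fibre coordinates with $\phi_{\alpha\bar\beta}=\delta_{\alpha\beta}$ and $\phi_{t\bar\beta}=0$. Let $\Delta=\phi^{\bar\beta\alpha}\partial_\alpha\partial_{\bar\beta}$. At that point,
$$(\log\det\phi_{\alpha\bar\beta})_{t\bar t}=\sum\phi_{\alpha\bar\alpha t\bar t}-\sum|\phi_{t\alpha\bar\beta}|^2,$$
$$\Delta\psi=\sum\phi_{\alpha\bar\alpha t\bar t}-\sum|\phi_{t\alpha\bar\beta}|^2-\sum|\phi_{t\bar\alpha\bar\beta}|^2 .$$
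The last sum is $|A|^2$. So, relative to $\frac{i}{2\pi}dt\wedge d\bar t$, the horizontal component of $\rho$ is $\Delta\psi+|A|^2$, and that of $\Theta$ is $\psi$.

On the fibres, the cscK equation reads $n\rho\wedge\Theta^{n-1}=\mu\Theta^n$. Therefore
$$\eta=\Big(\int_{X_t}\big(\Delta\psi+|A|^2+\mu\psi-\mu\psi\big)\Theta^n\Big)\frac{i}{2\pi}dt\wedge d\bar t=\Big(\int_{X_t}|A|^2\,\Theta^n\Big)\frac{i}{2\pi}dt\wedge d\bar t.\tag{7}$$
This proves the first two assertions.

Suppose that $\eta=0$, so that $A=0$ in every direction. Let $w$ be the horizontal lift of a real vector field on $Z$. The bracket $[w,\partial_{\bar\beta}]$ is vertical, and its $(1,0)$-part vanishes because $A=0$. Hence parallel transport between fibres is biholomorphic.

If $w_1,w_2$ lift commuting vector fields, then $[w_1,w_2]$ is vertical and restricts to a real holomorphic vector field on each fibre. Since $d\Theta=0$, on each fibre we have
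$$\iota_{[w_1,w_2]}\Theta=d\big(\Theta(w_1,w_2)\big).$$
The function $\Theta(w_1,w_2)$ has a critical point on the compact fibre. So $[w_1,w_2]=0$ by (V), and the connection is flat.

Parallel transport now gives a diffeomorphism $F\times\widetilde Z\to X\times_Z\widetilde Z$ over the universal cover $\widetilde Z$. It is holomorphic along $F$. It is also holomorphic along $\widetilde Z$, because the horizontal distribution of a $(1,1)$-form is complex. ∎

## 4. Proofs of the main results

**Proposition 4.1.** *For every minimal family $f:X\to B$ and every $\varepsilon>0$, the class $\lambda_\varepsilon$ is pulled back from $H^2(\pi_1(B),\mathbb R)$.*

*Proof.* By Hopf's exact sequence
$$\pi_2(B)\to H_2(B)\to H_2(\pi_1(B))\to0,$$
it suffices to show that $\lambda_\varepsilon$ vanishes on every smooth map $S^2\to B$.

Let $P\to S^2$ be the pulled-back bundle, with the pullback of $\omega$ and the given complex structures on the fibres. Condition (N) holds because the fibres have nef canonical bundle. Let $\sigma$ be the class from Theorem 2.1. Apply (1) to $u=\xi+sK$, and compare the constant and linear terms in $s$. Since $K\cdot\sigma=0$,
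$$\int_P\xi^{n+1}=(n+1)(\xi\cdot\sigma)\int_F\xi^n,$$
$$\int_PK\xi^n=n(\xi\cdot\sigma)\int_FK\xi^{n-1}=\mu\,(\xi\cdot\sigma)\int_F\xi^n .$$
Hence $\lambda_\varepsilon$ evaluates to zero on the sphere. ∎

**Proof of Theorems B and A.** Choose $\varepsilon$ as in Lemma 3.1 for the family over $Z$. By Proposition 3.2, $g^*\lambda_\varepsilon=[\eta]$, where $\eta$ is semipositive and has rank at least $d$ at some point. By Proposition 4.1, $[\eta]$ is pulled back from $H^2(\Gamma,\mathbb R)$.

If $\omega_Z$ is a Kähler form on $Z$, then
$$\int_Z\eta^d\wedge\omega_Z^{\dim Z-d}>0 .$$
This proves part 1. If $H^2(\Gamma,\mathbb R)=0$, then $\eta$ is an exact semipositive form on a compact Kähler manifold, so $\eta=0$. Proposition 3.2 gives part 2. Theorem A is the case $Z=B$. ∎

**Proof of the Corollary.** Apply Theorem B(2) to a Kähler resolution of $W^{\rm norm}$. For the second statement, apply it to a resolution of a compact irreducible subvariety of the universal cover, for which $\Gamma$ is trivial. ∎

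**Proof of Theorem C.** Choose $\omega$ in the class $K=c_1(K_{X/C})$. Parallel transport makes $X\to C$ a bundle with structure group $G=\operatorname{Symp}(F)$.

Suppose the monodromy in $\pi_0G$ is finite. After a finite étale base change it is trivial. The $G$-bundle is then trivial over the complement of a disc in $C$, so it is obtained by clutching along a single loop in $G$. It is therefore the pullback of a $G$-bundle $P\to S^2$ under a map $C\to S^2$ of degree one. The vertical Chern class is natural, so
$$\int_XK^{n+1}=\int_PK^{n+1}.$$

The class $K$ on $P$ restricts to the symplectic class of each fibre. By Thurston's construction [MS, Ch. 6], the fibrewise symplectic forms extend to a closed 2-form on $P$. Condition (N) holds for any compatible $J^v$, because $K\cdot\beta$ is the symplectic area of $\beta$. Theorem 2.1 gives $\int_XK^{n+1}=0$.

In this case $\lambda_\varepsilon=\frac{(1+\varepsilon)^n}{n+1}f_*K^{n+1}$. So $\eta=0$, and the family is isotrivial by Proposition 3.2. This is a contradiction.

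For the last assertion, write the relevant connected component of the moduli stack as $[\mathcal H/\mathrm{PGL}_{r+1}]$, where $\mathcal H$ parametrizes $m$-canonically embedded manifolds. Its homotopy type is that of the homotopy quotient of $\mathcal H$ by $\mathrm{PU}(r+1)$. Equip the fibres over $\mathcal H$ with $1/m$ times the Fubini–Study form. Nearby fibres are $C^\infty$-close submanifolds, so Moser's argument makes this a $\mathrm{PU}(r+1)$-equivariant $G$-bundle. It descends to the homotopy quotient.

Its pullback to $C$ is isomorphic to the bundle above, because cohomologous fibrewise Kähler forms are joined by a linear path. Thus the symplectic monodromy factors through the fundamental group of the stack. ∎

## 5. Stable pairs

Following [CMZ], a family of pairs is **relatively snc** if the morphism is smooth, the boundary has simple normal crossings, and every stratum of the boundary is smooth over the base.

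This section uses three further results.

* Chen–Ruan [CR]: (G1)–(G3) hold for closed symplectic orbifolds. Cohomology is replaced by Chen–Ruan cohomology with its age grading, and the class $u$ in (G2) is untwisted.
* Tseng–Wang [TW, main theorem]: (G4) holds for orbifold bundles over $S^2$ obtained by clutching along a Hamiltonian loop.
* Patakfalvi–Xu [PX]: for a family of KSBA stable pairs $(X,D)\to B$, the class $f_*c_1(K_{X/B}+D)^{n+1}$ is pulled back from an ample class on the coarse moduli space.

**Theorem D.** *Let $f:(X,D=\sum a_iD_i)\to B$ be a relatively snc family of KSBA stable pairs over a smooth variety. Assume that each $a_i$ equals $1$, or equals $1-1/m_i$ for an integer $m_i\ge2$. Let $g:Z\to B$ be a morphism from a smooth projective variety, and let $d$ be the variation of the family over $Z$. Then Theorem B(1) holds for $\Gamma=g_*\pi_1(Z)$. In particular, $\Gamma$ is infinite if $d>0$.*

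*Proof.* Replace each coefficient $1$ by $1-1/m$ with $m\gg0$. This preserves relative ampleness and the variation.

Let $\mathcal Y\to X$ be the orbifold obtained by taking an $m_i$-th root along each $D_i$. By the snc hypothesis, $\mathcal Y\to B$ is a proper submersion. Its relative canonical class $K$ is the pullback of $c_1(K_{X/B}+D)$.

Fix a smooth map $S^2\to B$, and let $P\to S^2$ be the pullback of $\mathcal Y$. Let $\theta$ be a closed fibrewise Kähler form on $X$, and let $s_i$ be the canonical section of $\mathcal O(D_i)$ with a smooth Hermitian norm. For small $\delta>0$, the closed form
$$\theta+\delta\sum_i dd^c|s_i|^{2/m_i}$$
is smooth in orbifold charts and Kähler on the fibres over the image of $S^2$. Parallel transport along meridians presents $P$ by a clutching loop. This loop is Hamiltonian because the form is closed. Condition (N) holds because $K_{X/B}+D$ is relatively ample.

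The orbifolds $P$ and $F$ are effective. A twisted sector therefore has positive age, and its age plus its complex dimension is less than the complex dimension of the orbifold. So the Chen–Ruan degrees of $P$ lie in $[0,n+1]$, and for both $P$ and $F$ the degree zero part is spanned by $1$.

These are the only properties of the grading used in Steps 1–4 of Section 2. In particular, those steps never use that degrees are integers. They apply unchanged to the classes of even ordinary degree on the sectors, and give $\int_PK^{n+1}=0$.

Thus $f_*c_1(K_{X/B}+D)^{n+1}$ vanishes on $\pi_2(B)$, so it comes from $H^2(\pi_1(B),\mathbb R)$. Its pullback to $Z$ is also the pullback of an ample class under a morphism with $d$-dimensional image. Its $d$-th power is therefore nonzero. ∎

## References

[BB] R. Berman, B. Berndtsson, *Convexity of the K-energy on the space of Kähler metrics and uniqueness of extremal metrics*, J. Amer. Math. Soc. 30 (2017).

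[CC] X. Chen, J. Cheng, *On the constant scalar curvature Kähler metrics (II): existence results*, J. Amer. Math. Soc. 34 (2021).

[Ch] G. Chen, *The J-equation and the supercritical deformed Hermitian–Yang–Mills equation*, Invent. Math. 225 (2021).

[CMZ] S. Casalaina-Martin, S. Zhjeqi, *Moduli spaces of snc klt KSBA stable pairs are naturally of log general type*, arXiv:2607.15203; *Moduli spaces of varieties of general type are naturally of log general type*, arXiv:2608.01441.

[CP] F. Campana, M. Păun, *Foliations with positive slopes and birational stability of orbifold cotangent bundles*, Publ. Math. IHÉS 129 (2019).

[CR] W. Chen, Y. Ruan, *Orbifold Gromov–Witten theory*, Contemp. Math. 310 (2002).

[De] Y. Deng, *On the hyperbolicity of base spaces for maximally variational families of smooth projective varieties*, arXiv:1806.01666.

[FO] K. Fukaya, K. Ono, *Arnold conjecture and Gromov–Witten invariant*, Topology 38 (1999).

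[FS] A. Fujiki, G. Schumacher, *The moduli space of extremal compact Kähler manifolds and generalized Weil–Petersson metrics*, Publ. RIMS 26 (1990).

[Fu] A. Fujiki, *On automorphism groups of compact Kähler manifolds*, Invent. Math. 44 (1978).

[Hi] A. Hirschi, *Properties of Gromov–Witten invariants defined via global Kuranishi charts*, arXiv:2312.03625.

[JSS] W. Jian, Y. Shi, J. Song, *A remark on constant scalar curvature Kähler metrics on minimal models*, arXiv:1805.06863.

[Ko] J. Kollár, *Shafarevich Maps and Automorphic Forms*, Princeton University Press, 1995.

[LMP] F. Lalonde, D. McDuff, L. Polterovich, *Topological rigidity of Hamiltonian loops and quantum homology*, Invent. Math. 135 (1999).

[LSZ] X. Lü, R. Sun, K. Zuo, *Topological hyperbolicity of moduli spaces of elliptic surfaces*, arXiv:2103.12490.

[M1] D. McDuff, *Quantum homology of fibrations over $S^2$*, Internat. J. Math. 11 (2000); arXiv:math/9905092.

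[M2] D. McDuff, *Monodromy in Hamiltonian Floer theory*, Comment. Math. Helv. 85 (2010); arXiv:0801.1328.

[MS] D. McDuff, D. Salamon, *Introduction to Symplectic Topology*, 3rd ed., Oxford University Press, 2017.

[PS] M. Popa, C. Schnell, *Viehweg's hyperbolicity conjecture for families with maximal variation*, Invent. Math. 208 (2017).

[PX] Z. Patakfalvi, C. Xu, *Ampleness of the CM line bundle on the moduli space of canonically polarized varieties*, Algebr. Geom. 4 (2017).

[SD] Z. Sjöström Dyrefelt, *Existence of cscK metrics on smooth minimal models*, arXiv:2004.02832.

[Se] P. Seidel, *$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings*, Geom. Funct. Anal. 7 (1997).

[So] J. Song, *Nakai–Moishezon criterions for complex Hessian equations*, arXiv:2012.07956.

[Ta] B. Taji, *The isotriviality of smooth families of canonically polarized manifolds over a special quasi-projective base*, Compos. Math. 152 (2016).

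[Ti] G. Tian, *On Kähler–Einstein metrics on certain Kähler manifolds with $C_1(M)>0$*, Invent. Math. 89 (1987).

[TW] H.-H. Tseng, D. Wang, *Seidel representation for symplectic orbifolds*, arXiv:1207.4246.

[TY] W.-K. To, S.-K. Yeung, *Finsler metrics and Kobayashi hyperbolicity of the moduli spaces of canonically polarized manifolds*, Ann. of Math. 181 (2015).

[VZ] E. Viehweg, K. Zuo, *Base spaces of non-isotrivial families of smooth minimal models*, in Complex Geometry, Springer, 2002; *On the Brody hyperbolicity of moduli spaces for canonically polarized manifolds*, Duke Math. J. 118 (2003).

[WW] C. Wei, L. Wu, *Hyperbolicity for log smooth families with maximal variation*, Int. Math. Res. Not. (2023).
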